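\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand\E{{\mathbb E}}
\newcommand\Prob{{\mathbb P}}
\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\T{{\mathbb T}}
\newcommand\F{{\mathcal F}}
\newcommand\cN{{\mathcal N}}
\newcommand\one{{\bf 1}}
\newcommand\bra[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Lee--Yang zeros of random ferromagnets:\\
localization and Poisson statistics in the Griffiths phase}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the Ising ferromagnet on $\Z^d$, $d\ge2$, with independent random couplings that have a density. In the Griffiths phase its Lee--Yang zeros accumulate at zero field. We prove that the unfolded zeros near every sufficiently small positive angle converge to a Poisson process, at any temperature of this phase where the averaged two-point function decays fast enough. This includes an explicit interval of temperatures. The main tool is an inequality of Simon--Lieb type that holds in an arbitrary imaginary field.
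\end{abstract}

\section{Introduction}
\subsection{Background}
The random-bond Ising ferromagnet on the torus $\T_L=(\Z/L\Z)^d$ has the partition function
\begin{equation}\label{model}
 \sum_{\sigma\in\{\pm1\}^{\T_L}}
 \exp\Big(\beta\sum_{uv}J_{uv}\sigma_u\sigma_v+h\sum_x\sigma_x\Big),
\end{equation}
where the couplings $J_{uv}>0$ of nearest neighbors are independent and identically distributed. By the theorem of Lee and Yang \cite{LY}, its zeros in $h$ are purely imaginary. Let $\beta_c$ be the critical point of the model with all couplings equal to one. If $\beta J$ can exceed $\beta_c$, a paramagnetic sample contains arbitrarily large ordered regions, and these bring zeros close to $h=0$. This mechanism was found by Griffiths \cite{Gri}, and the corresponding range of temperatures is called the Griffiths phase.

The mean density of these zeros has been studied heuristically \cite{BH} and numerically \cite{RL} by attributing them to separate rare regions. Smoothness in a real field is known in part of the phase \cite{DKP}. The picture resembles Anderson localization near a spectral edge, and a related analogy is drawn in \cite{BCS}. It suggests that nearby zeros are independent, like the localized eigenvalues of a random Schr\"odinger operator \cite{Mol,Min}. However, the rare regions are coupled to each other, and at the zeros there is no positive Gibbs measure with which to separate them.

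Rigorous information on individual zeros is scarce. For the homogeneous model, the limit of the first zero was identified by Jiang and Newman \cite{JN}, who point out that the behavior of the other zeros is open. For translation invariant models at very low temperature the zeros are regularly spaced \cite{BBCKK}. In one dimension they are eigenvalues of a CMV matrix \cite{DMY}. Poisson statistics are known for CMV matrices with rotation invariant coefficients \cite{Sto}, a class that does not contain the Ising chain. We know of no result on the local statistics of the zeros of \eqref{model} with random couplings and $d\ge2$.

In this paper we determine these statistics for the zeros that produce the Griffiths singularity.

\subsection{Notations}
Throughout, $d\ge2$, $L\ge3$, $n=L^d$ and $t_e=\tanh(\beta J_e)$. For a finite graph $G=(V,E)$ and complex \emph{angles} $(\theta_x)_{x\in V}$, put
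\[
 Z_G[f]=2^{-|V|}\sum_\sigma f(\sigma)\prod_{uv\in E}(1+t_{uv}\sigma_u\sigma_v)
 \prod_{x\in V}e^{i\theta_x\sigma_x},
\]
and let $Z_G=Z_G[1]$ and $\bra f_G=Z_G[f]/Z_G$. We write
\[
 g_x^G=-i\bra{\sigma_x}_G,\qquad
 \chi_G(x,y)=\bra{\sigma_x\sigma_y}_G-\bra{\sigma_x}_G\bra{\sigma_y}_G .
\]
For real angles, $Z_G$, $g_x^G$ and $\chi_G$ are real by spin flip. A set of vertices is identified with the subgraph it induces. The graph $G-e$ is $G$ without the edge $e$. We denote by $\partial B$ the set of edges $uv$ with $u\in B$ and $v\notin B$, by $|\cdot|$ the maximum norm on $\Z^d$, and by $B_r(x)$ the cube of radius $r$ around $x$.

When all angles equal $\theta$ we write $Z_G(\theta)$. On the torus this is a constant multiple of \eqref{model} at $h=i\theta$. Its zeros are real and $\pi$-periodic. Those in $(0,\pi)$ are denoted by $\lambda_1\le\dots\le\lambda_{|V|}$, and $N_G(I)$ is the number of them in $I$. Each site carries a probability measure $\mu_x^G$, with
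\begin{equation}\label{weights}
 g_x^G(\theta)=\int\cot(\lambda-\theta)\,\mu_x^G(d\lambda),
 \qquad \sum_x\mu_x^G=\sum_j\delta_{\lambda_j};
\end{equation}
see Appendix~\ref{app}. The \emph{weight} $\mu_x^G(\{\lambda_j\})$ takes the place of the squared amplitude of an eigenfunction.

By translation invariance, the mean empirical measure of the zeros on the torus is $\nu_L=\E\mu_0^{\T_L}$. Its Fourier coefficients are determined by the quenched free energy in a real field. Since the latter converges, $\nu_L$ converges weakly on $\R/\pi\Z$ to a measure $\nu$. We set $\cN(\theta)=\nu((0,\theta])$. Finally, $\bra{\sigma_0\sigma_x}$ without a subscript is the zero-field correlation on $\Z^d$ with free boundary conditions.

\subsection{Results}
We make two assumptions.
\begin{itemize}
\item[(H1)] The couplings have a density $p$ that vanishes outside an interval $(J_-,J_+)$, where $0\le J_-<J_+\le\infty$. It has a positive lower bound on each compact subset of this interval, and $\sup_Jp(J)\sinh(2\beta J)<\infty$.
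\item[(H2)] We have $\beta J_+>\beta_c$, and $\E\bra{\sigma_0\sigma_x}\le D|x|^{-120d}$ for some $D$ and all $x\neq0$.
\end{itemize}

\begin{theorem}\label{main}
Under {\rm(H1)} and {\rm(H2)} there is $\theta_0>0$ such that the following hold for every $\theta\in(0,\theta_0)$ as $L\to\infty$.
\begin{itemize}
\item[\rm(i)] The process $\sum_j\delta_{n(\cN(\lambda_j)-\cN(\theta))}$ converges in law to the Poisson process on $\R$ of intensity one.
\item[\rm(ii)] If $\cN$ is differentiable at $\theta$, as it is almost everywhere, then $\cN'(\theta)>0$ and $\sum_j\delta_{n(\lambda_j-\theta)}$ converges in law to the Poisson process of intensity $\cN'(\theta)$.
\end{itemize}
\end{theorem}

Assumption (H2) concerns only the ordinary Gibbs measure at zero field, and it involves no small parameter. By Lemma~\ref{jensen} it holds whenever
\begin{equation}\label{window}
 \beta J_+>\beta_c\qquad\text{and}\qquad\E\tanh(\beta J)<\tanh\beta_c .
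\end{equation}
For every law with a density this is a nonempty interval of values of $\beta$. For instance, if $d=2$ and $J$ is uniform on $[0,1]$, Theorem~\ref{main} applies for $0.45\le\beta\le0.94$.

If the couplings are unbounded, the Griffiths phase extends to infinite temperature, and the Poisson region then grows to fill the range of angles.

\begin{theorem}\label{high}
Suppose that $p$ has a positive lower bound on each compact subset of $(0,\infty)$ and that $p(J)\le C_1e^{-c_1J}$ with $c_1>0$. For every $\theta_*<\pi/2$ there is $\beta_0>0$ such that, for $0<\beta<\beta_0$, the conclusions of Theorem~\ref{main} hold with $\theta_0=\theta_*$.
\end{theorem}

\begin{remark}
The decay in (H2) is expected in the whole paramagnetic phase, but we do not prove this. We also do not treat the very smallest zeros, which correspond to $\theta=0$. Some continuity of the law is needed: under strong Bernoulli dilution, identical finite clusters give zeros with multiplicity of order $n$.
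\end{remark}

The proof follows the scheme of Molchanov \cite{Mol} and Minami \cite{Min}, with unfolding as in \cite{GK}. For $d\ge2$ we have no local operator whose spectrum is the set of zeros, so two of the usual tools need replacements. The geometric resolvent identity is replaced by Theorem~\ref{SL}, a weak form of the Simon--Lieb inequality \cite{Sim,Lie} that remains true in an imaginary field. It allows a multiscale argument in the manner of \cite{FS,DK}. Monotone spectral averaging is also unavailable, because a coupling moves different zeros in different directions. We obtain a Minami estimate from the Loomis--Whitney inequality instead. The interlacing used there is suggested by \cite{CGK}, the fractional moments by \cite{AM}, and the lower bound on $\nu$ by \cite{Weg,HM}.

Section~\ref{sec:P} derives the Poisson limit from three conditions. Section~\ref{sec:D} reduces the main one, locality of the weights, to an estimate in a single cube. Section~\ref{sec:G} checks the conditions in the Griffiths phase and proves both theorems. Appendix~\ref{app} contains the form of the Lee--Yang theorem that we use.

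\section{Poisson statistics}\label{sec:P}
In this section the temperature is arbitrary and $K$ is a compact interval in $(0,\pi/2)$. We work with the following conditions.
\begin{itemize}
\item[A.] (Regularity) The variables $t_e$ are i.i.d., with a density on $(0,1)$ bounded by $M/t$.
\item[B.] (Locality) For every $r\ge1$ and every interval $I\subset K$ there is a function $X_{r,I}$ of the couplings in $B_r(0)$ such that, for all $k$,
\[
 \E|\mu_0^{\T_L}(I)-X_{r,I}|\le C_kr^{-k}\qquad(L\ge2r+3),
\]
with $C_k$ independent of $r$, $I$ and $L$.
\item[C.] (Positive density) There is $c>0$ such that $\nu(I)\ge c|I|$ for all intervals $I\subset K$.
\end{itemize}

\begin{theorem}\label{general}
Under Conditions A, B and C, conclusions {\rm(i)} and {\rm(ii)} of Theorem~\ref{main} hold at every interior point $\theta$ of $K$.
\end{theorem}

We will compare the torus with many independent small tori, and show that a small torus rarely has two zeros in the observation window. In the next two lemmas $G$ is any finite graph with degrees at most $2d$, and the angles at some sites may be shifted by $\pi/2$. Such a shift at $x$ amounts to inserting $i\sigma_x$, and \eqref{weights} remains valid on $\R/\pi\Z$. Let $\F_U$ be the $\sigma$-field generated by the couplings of the edges that do not meet $U$.

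\begin{lemma}\label{apriori}
Assume Condition A. Let $0<s<1$, $\theta\in(0,\pi/2)$, $\eta\ge0$ and $|U|\le2$. Then at the angle $\theta+i\eta$,
\[
 \E\Big[\Big|\Big\langle\prod_{x\in U}\sigma_x\Big\rangle_G\Big|^s\,\Big|\,\F_U\Big]
 \le C(d,M,s)\,\omega(\theta)^{s|U|},
 \qquad\omega(\theta):=\max(\tan\theta,\cot\theta).
\]
\end{lemma}
\begin{proof}
We have $|1+at|\ge|1-|a|t|$. Splitting according to whether the right side is less than $1/2$ gives
\[
 \kappa:=\sup_{a\in\C}\E|1+at|^{-s}\le2+4M/(1-s).
\]
Let $\Phi=\sum_Fc_Ft^F$, with $t^F=\prod_{e\in F}t_e$, be a nonzero multiaffine polynomial in $m$ of the couplings. We claim that
\begin{equation}\label{multi}
 \E|c_Ft^F/\Phi|^s\le(1+\kappa)^m .
\end{equation}
Write $\Phi=\Phi_0+t_e\Phi_1$. Averaged over $t_e$, both $|\Phi_0/\Phi|^s$ and $|t_e\Phi_1/\Phi|^s=|1-\Phi_0/\Phi|^s$ are at most $1+\kappa$. The claim follows by induction, applied to $\Phi_0$ if $e\notin F$ and to $\Phi_1$ if $e\in F$.

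Now expand $Z_G=\sum_Fc_Ft^F$ in the at most $4d$ couplings that meet $U$. This polynomial is almost surely nonzero, since $Z_G\ne0$ when all couplings vanish. For $x\in U$, the sum over $\sigma_x$ contributes to $c_F$ a factor $\cos\theta_x$ or $i\sin\theta_x$, and inserting $\sigma_x$ exchanges the two. Both $|\tan\theta_x|$ and $|\cot\theta_x|$ are at most $\omega(\theta)$. Hence $|Z_G[\prod_U\sigma_x]|\le\omega^{|U|}\sum_F|c_F|t^F$, and \eqref{multi} gives the bound.
\end{proof}

\begin{lemma}[Wegner estimate]\label{wegner}
Assume Condition A. For $0<s<1$ and every interval $I$ centered in $K$,
\[
 \E[\mu_x^G(I)^s\mid\F_{\{x\}}]\le C|I|^s,\qquad
 \Prob(N_G(I)\ge1)\le C|V|^2|I|^s,
\]
where $C$ depends only on $d,M,s$ and $K$.
\end{lemma}
\begin{proof}
We use the identity
\begin{equation}\label{kernel}
 \im\cot(\lambda-\theta-i\eta)=\sum_{k\in\Z}\frac{\eta}{(\lambda+k\pi-\theta)^2+\eta^2}.
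\end{equation}
It gives $\mu_x^G([\theta-\eta,\theta+\eta])\le2\eta|g_x^G(\theta+i\eta)|$, so the first bound follows from Lemma~\ref{apriori}. If $N_G(I)\ge1$, then $\mu_x^G(I)\ge1/|V|$ for some $x$, and Markov's inequality gives the second bound.
\end{proof}

The next lemma describes the effect of one coupling.

\begin{lemma}\label{edge}
Let $e=uv$ be an edge of $G$, and put $Z_0=Z_{G-e}$ and $Z_1=Z_{G-e}[\sigma_u\sigma_v]$.
\begin{itemize}
\item[\rm(i)] If $N_G(I)\ge2$ for an interval $I$, then $Z_0Z_1$ has a zero in $I$.
\item[\rm(ii)] As $t_e$ varies in $[0,1)$, the number $N_G((0,\theta])$ changes by at most one.
\end{itemize}
\end{lemma}
\begin{proof}
(i) We have $Z_G=Z_0+t_eZ_1$. By Appendix~\ref{app}, $Z_0+tZ_1$ has only real zeros for every $t\in[0,\infty)$. Suppose that $Z_0Z_1$ does not vanish in $I$. Then $f=-Z_0/Z_1$ is positive on $I$ and takes the value $t_e$ twice there, counting multiplicity. So $f$ has a critical point with a positive critical value $t_*$. Near this point, the equation $f=t$ has a nonreal solution for some real $t$ close to $t_*$. This is a contradiction.

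(ii) If $Z_0(\theta)Z_1(\theta)\ne0$, then $\theta$ is a zero for at most one value of $t_e$, and this zero is simple by (i). The zeros move continuously and never reach $\pi\Z$, so the count changes by at most one. The remaining $\theta$ follow by right continuity.
\end{proof}

\begin{lemma}[Minami estimate]\label{minami}
Assume Condition A. For every interval $I\subset K$,
\[
 \Prob(N_{\T_L}(I)\ge2)\le Cn^4|I|^{1+1/(4d)} .
\]
In particular, the zeros in $K$ are almost surely simple.
\end{lemma}
\begin{proof}
The event is the union over $x$ of the events
\[
 \mathcal E_x=\{N_{\T_L}(I)\ge2,\ \mu_x^{\T_L}(I)\ge1/n\}.
\]
For an edge $e$ at $x$, let $\mathcal A_e$ be the event that the function $Z_0Z_1$ of Lemma~\ref{edge} has a zero in $I$. This event contains $\mathcal E_x$ and does not depend on $t_e$. Up to sign, $Z_1$ is $Z_0$ with two angles shifted by $\pi/2$. Thus Lemma~\ref{wegner} gives
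\[
 \Prob(\mathcal A_e)\le Cn^2|I|^s,\qquad
 q:=\Prob(\mathcal E_x\mid\F_{\{x\}})\le Cn|I|^s .
\]
The Loomis--Whitney inequality for product probability measures \cite{Fin} states that $\Prob(\bigcap_{i=1}^m\mathcal A_i)^{m-1}\le\prod_i\Prob(\mathcal A_i)$ on a product of $m$ spaces, if $\mathcal A_i$ does not depend on the $i$th coordinate. Apply it to the $2d$ couplings at $x$. With $q_e=\Prob(\mathcal A_e\mid\F_{\{x\}})$, we get
\[
 q\le q^{1/(2d)}\prod_{e\ni x}q_e^{1/(2d)}
 \le(Cn|I|^s)^{1/(2d)}\,\frac1{2d}\sum_{e\ni x}q_e .
\]
Take expectations, sum over $x$, and choose $s=(4d+1)/(4d+2)$. Simplicity follows by covering $K$ with short intervals.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Lemma~\ref{wegner} gives $\nu_L(I)\le C|I|^s$. Hence $\nu$ has no atom in $K$, and $\nu_L(I)\to\nu(I)$ for intervals $I\subset K$. Condition B then implies
\begin{equation}\label{mean}
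 |\nu_L(I)-\nu(I)|\le2C_kr^{-k}\qquad(L\ge2r+3).
\end{equation}
Let $I_1,\dots,I_b$ be disjoint intervals that depend on $n$, lie in a common interval $I\subset K$ of length $O(1/n)$, and satisfy $n\nu(I_a)\to\kappa_a<\infty$. It is enough to show that the $N_{\T_L}(I_a)$ converge jointly to independent Poisson variables with means $\kappa_a$. Indeed, for (i) we take the preimages of fixed bounded intervals under $n(\cN(\cdot)-\cN(\theta))$. These lie within $O(1/n)$ of $\theta$ by Condition C. For (ii) we take their preimages under $n(\cdot-\theta)$, and Condition C gives $\cN'(\theta)>0$.

Put $\ell=\lfloor n^{1/(32d^2)}\rfloor$ and $r=\lfloor\sqrt\ell\rfloor$, and fix $k$ so that $r^{-k}=o(1/n)$. Place $m=\lfloor L/\ell\rfloor^d$ disjoint cubes of side $\ell$ in $\T_L$. Close each of them into a torus by adding edges with new independent couplings. This produces independent copies $T_1,\dots,T_m$ of $\T_\ell$.

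Call a site $x$ \emph{inner} if $B_r(x)$ lies in one of the cubes. All but $o(n)$ sites are inner. For an inner site $x\in T_j$, Condition B shows that $\mu_x^{\T_L}(I_a)$ and $\mu_x^{T_j}(I_a)$ are both within $o(1/n)$ in $L^1$ of the same variable. For any other site, each such weight has mean $O(1/n)$ by \eqref{mean}. Summing over the sites and using \eqref{weights}, we obtain
\[
 \E\Big|N_{\T_L}(I_a)-\sum_{j=1}^mN_{T_j}(I_a)\Big|\to0 .
\]
By \eqref{mean}, $m\,\E N_{T_1}(I_a)\to\kappa_a$. By Lemma~\ref{minami},
\[
 m\,\E[N_{T_1}(I);\,N_{T_1}(I)\ge2]\le Cm\ell^{5d}n^{-1-1/(4d)}\le Cn^{-1/(8d)} .
\]
Thus the independent vectors $(N_{T_j}(I_a))_{a\le b}$ equal the $a$th unit vector with probability $(\kappa_a+o(1))/m$, and take any other nonzero value with total probability $o(1/m)$. Their sum has the required Poisson limit.
\end{proof}

\section{Decay of correlations in an imaginary field}\label{sec:D}
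For $x\in B\subset V$ and real angles in $B$ with $Z_B\ne0$, define
\[
 S(B,x)=\sum_{uv\in\partial B}|\chi_B(x,u)| .
\]
This quantity depends only on the couplings and angles inside $B$. For cubes in $\Z^d$ with all angles equal to $\theta\in(0,\pi/2)$ it is defined almost surely, and we put
\[
 \delta_r(\theta)=\E\min\{1,S(B_r(0),0)\}.
\]

\begin{theorem}\label{criterion}
Assume Condition A. There is $c_0=c_0(d,M)>0$ with the following property. Suppose that, for some $r_0\ge1$ and a compact interval $K'\subset(0,\pi/2)$,
\begin{equation}\label{start}
 \delta_{r_0}(\theta)\le c_0\,\omega(\theta)^{-2}r_0^{-114d}\qquad\text{for all }\theta\in K'.
\end{equation}
Then Condition B holds on every compact interval $K$ in the interior of $K'$.
\end{theorem}

The proof rests on a deterministic inequality. Call $B\subset V$ \emph{regular} if the edges of $\partial B$ have distinct outer endpoints. Cubes in $\Z^d$ are regular, and so is $B_r(x)$ in $\T_L$ when $L\ge2r+3$.

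\begin{theorem}\label{SL}
Let $G$ be a finite graph with couplings $t_e\in[0,1)$ and arbitrary real angles. Let $B$ be regular, $x\in B$, $y\notin B$ and $Z_BZ_G\ne0$. Then
\[
 |\chi_G(x,y)|\le S(B,x)\sum_{uv\in\partial B}|\chi_G(v,y)| .
\]
\end{theorem}

We prove it by detaching $B$ through a deformation that preserves the Lee--Yang property. Replace the factor of each edge $uv\in\partial B$ by
\[
 1+t_{uv}\sigma_u\sigma_v+iw\sigma_v,\qquad w\in\C,
\]
and denote the resulting quantities by $Z^w$ and $g_x^w$. The original model is $w=0$.

\begin{lemma}\label{deform}
Let $B$ be regular and $x\in B$. Suppose that the angles in $B$ are real with $Z_B\neq0$, and that all other angles have imaginary part at least $\eta>0$. Then, for $\im w>-\tanh(\eta/2)$, we have $Z^w\ne0$ and
\[
 |g_x^w-g_x^B|\le\frac{S(B,x)}{\im w+\tanh(\eta/2)} .
\]
\end{lemma}
\begin{proof}
First add $i\varepsilon$ to the angles in $B$. Move a factor $e^{-\eta\sigma_v/2}$ from each outer endpoint $v$ to its edge in $\partial B$. All angles stay in the upper half-plane. By \eqref{admissible}, Theorem~\ref{asano} applies for $\im w>-\tanh(\eta/2)$, and it gives $Z^w\ne0$ and $\im g_x^w>0$.

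At $\varepsilon=0$ the polynomial $w\mapsto Z^w$ has leading coefficient $Z_B\,Z_{V\setminus B}[\prod_vi\sigma_v]$. The second factor is a partition function with shifted angles in the upper half-plane, so this coefficient is not zero. By Hurwitz's theorem, $Z^w\ne0$ and $\im g_x^w\ge0$ on the same half-plane when $\varepsilon=0$.

As $w\to\infty$, the product of the boundary factors is
\[
 \prod_{uv\in\partial B}(iw\sigma_v)\,
 \Big[\Big(1-\frac iw\sum_{uv\in\partial B}\sigma_v\Big)
 \Big(1-\frac iw\sum_{uv\in\partial B}t_{uv}\sigma_u\Big)+O(w^{-2})\Big].
\]
Up to the error term, this separates the inner from the outer spins. Therefore
\[
 g_x^w=g_x^B-\frac\gamma w+O(w^{-2}),\qquad
 \gamma=\sum_{uv\in\partial B}t_{uv}\chi_B(x,u).
\]
Since $g_x^B$ is real, the Herglotz representation shows that $g_x^w-g_x^B$ is the Stieltjes transform, at the point $w+i\tanh(\eta/2)$, of a positive measure of mass $\gamma$. As $\gamma\le S(B,x)$, the bound follows.
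\end{proof}

\begin{lemma}\label{twospin}
Let all angles be real, let $Z_G=0$, and let $e=uv$ be an edge with coupling $t\in[0,1)$. Then
\[
 |Z_{G-e}[\sigma_v]|\le|Z_G[\sigma_v]|,\qquad
 2\sqrt t\,|\partial_tZ_G|\le|Z_G[\sigma_u+\sigma_v]| .
\]
\end{lemma}
\begin{proof}
Let $P$ and $P'$ be the contributions to $Z_{G-e}$ of $(\sigma_u,\sigma_v)=(1,1)$ and $(1,-1)$. The opposite configurations contribute $\bar P$ and $\bar P'$. The bound \eqref{schur} for $R_u$, taken at $z_v=0$ and extended to real angles by continuity, gives $|P'|\le|P|$. Next,
\[
 0=Z_G=2(1+t)\re P+2(1-t)\re P' .
\]
Hence $|\re P|=\frac{1-t}{1+t}|\re P'|$, and so
\[
 |\im P|\ge|\im P'|,\qquad|\im P|\ge\frac{2\sqrt t}{1+t}|P| .
\]
By the first inequality, the imaginary numbers $Z_{G-e}[\sigma_u]=2i\im(P+P')$ and $Z_{G-e}[\sigma_v]=2i\im(P-P')$ cannot point in opposite directions. Since $Z_G[\sigma_v]=Z_{G-e}[\sigma_v]+tZ_{G-e}[\sigma_u]$, the first claim follows. The second follows from $|\partial_tZ_G|\le4|P|$ and $|Z_G[\sigma_u+\sigma_v]|=4(1+t)|\im P|$.
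\end{proof}

\begin{proof}[Proof of Theorem~\ref{SL}]
For every site $a$, differentiation shows that
\[
 \Gamma(a):=Z_GZ_G[\sigma_a\sigma_y]-Z_G[\sigma_a]Z_G[\sigma_y]=Z_G^2\,\chi_G(a,y)
\]
does not depend on $\theta_y$. Neither does $S=S(B,x)$. The real number $Z_G$ changes sign when $\theta_y$ increases by $\pi$. We may therefore move $\theta_y$ to a real value at which $Z_G=0$. There $\Gamma(a)=-Z_G[\sigma_a]Z_G[\sigma_y]$.

Multiply the bound of Lemma~\ref{deform} by $|Z^w|$ and let the outer angles tend to their real values. For $\im w>0$ this gives
\[
 \im w\,\big|iZ^w[\sigma_x]+g_x^BZ^w\big|\le S\,|Z^w| .
\]
Take $w=i\varepsilon$, divide by $\varepsilon$ and let $\varepsilon\to0$. Because $Z^w$ vanishes at $w=0$, we find
\[
 |Z_G[\sigma_x]|\le S\,\big|\partial_wZ^w|_{w=0}\big|
 \le S\sum_{e=uv\in\partial B}|Z_{G-e}[\sigma_v]|
 \le S\sum_{uv\in\partial B}|Z_G[\sigma_v]|,
\]
where the last step is Lemma~\ref{twospin}. Multiplying by $|Z_G[\sigma_y]|$ yields $|\Gamma(x)|\le S\sum_v|\Gamma(v)|$, which is the assertion.
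\end{proof}

We can now pass from one scale to the next.

\begin{lemma}\label{scale}
Assume Condition A. There is $A=A(d,M)\ge1$ such that, for all $r\ge1$ and $\theta\in(0,\pi/2)$,
\[
 \delta_{440r}(\theta)\le A\,\omega(\theta)\,r^{57d}\,\delta_r(\theta)^{3/2} .
\]
\end{lemma}
\begin{proof}
Let $G=B_{440r}(0)$, and let $\delta\in(0,1]$ be any number with $\delta\ge\delta_r(\theta)$. Call a radius $\rho\in\{110r,330r\}$ \emph{good} if
\[
 S(B_r(v),v)\le\delta^{1/4}\qquad\text{whenever }\big||v|-\rho\big|\le107r .
\]
By Markov's inequality, each radius fails to be good with probability at most $Cr^d\delta^{3/4}$. The two events involve disjoint sets of couplings. So some radius is good, except with probability $Cr^{2d}\delta^{3/2}$.

Let $W$ be the maximum of $|\chi_{B_\rho(0)}(u,v)|$ over $\rho\in\{110r,330r,440r\}$ and $u,v\in B_\rho(0)$. Lemma~\ref{apriori} and the Cauchy--Schwarz inequality give $\E|\chi|^{1/4}\le C\omega$ for each term. Hence $W\le\delta^{-6}$, except with probability $C\omega r^{2d}\delta^{3/2}$.

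Suppose that $\rho$ is good and $W\le\delta^{-6}$, and let $|y|=440r$. Theorem~\ref{SL} with $B=B_\rho(0)$ gives
\[
 |\chi_G(0,y)|\le Cr^{2d}W\max_{|v|=\rho+1}|\chi_G(v,y)| .
\]
Apply Theorem~\ref{SL} another $54$ times, each time with the cube of radius $r$ around the current site. Each step moves that site by $r+1$. All centers therefore satisfy $||v|-\rho|\le107r$, and all cubes lie in $B_{438r}(0)$. Each step contributes a factor $Cr^d\delta^{1/4}$, and the last correlation is at most $W$. Summing over the boundary of $G$, we get
\[
 S(G,0)\le Cr^{57d}W^2\delta^{54/4}\le Cr^{57d}\delta^{3/2}.
\]
Adding the probabilities of the two exceptional events proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Put $r_j=440^jr_0$ and
\[
 x_j=(A\omega)^2\,440^{228d}\,r_j^{114d}\,\delta_{r_j}(\theta).
\]
Lemma~\ref{scale} reads $x_{j+1}\le x_j^{3/2}$. Choose $c_0$ so that \eqref{start} means $x_0\le1/e$. Then
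\begin{equation}\label{fast}
 \sup_{K'}\delta_{r_j}\le\epsilon_j:=\exp(-(3/2)^j).
\end{equation}

Let $B=B_{r_j}(0)$ and $G=\T_L$ with $L\ge2r_j+3$. Let $\theta\in K$, and let $0<\eta\le1$ be smaller than the distance from $K$ to the complement of $K'$. Give the sites outside $B$ the angle $\theta+i\eta$, and the sites in $B$ a variable angle $\zeta$. With the ratios of \eqref{schur}, consider
\[
 f(\zeta)=\tfrac12(R_0^G-R_0^B)=\frac{i\,(g_0^B-g_0^G)}{(i+g_0^G)(i+g_0^B)} .
\]
This is a rational function of $e^{2i\zeta}$, bounded by one in the upper half-plane. For almost every real $\zeta$, Lemma~\ref{deform} at $w=0$ gives
\[
 |f(\zeta)|\le\min\{1,S(B,0)/\tanh(\eta/2)\}.
\]
Hence $\E|f(\zeta)|\le3\epsilon_j/\eta$ for almost every $\zeta\in K'$.

Let $\mathfrak h$ be harmonic measure on $\R$ seen from $\theta+i\eta$. It gives mass $1/2$ to $H=[\theta-\eta,\theta+\eta]$. The function $\log|f|$ is subharmonic and nonpositive, so Jensen's inequality yields
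\[
 |f(\theta+i\eta)|^2\le\exp\Big(2\int_H\log|f|\,d\mathfrak h\Big)\le2\int_H|f|\,d\mathfrak h .
\]
Thus $\E|f(\theta+i\eta)|^2\le3\epsilon_j/\eta$. At $\zeta=\theta+i\eta$ all angles are equal, and \eqref{weights} bounds both $g_0^G$ and $g_0^B$ by $\coth\eta\le2/\eta$. We conclude that
\begin{equation}\label{gclose}
 \E|g_0^G(\theta+i\eta)-g_0^B(\theta+i\eta)|\le C\eta^{-5/2}\epsilon_j^{1/2} .
\end{equation}

Let $I\subset K$ be an interval. By \eqref{kernel}, for either graph,
\[
 \Big|\mu_0(I)-\frac1\pi\int_I\im g_0(\theta+i\eta)\,d\theta\Big|
 \le\sqrt\eta+\mu_0\{\lambda:\operatorname{dist}(\lambda,\partial I)\le\sqrt\eta\}.
\]
The right side has mean at most $C\eta^{1/4}$, by Lemma~\ref{wegner} with $s=1/2$. Taking $\eta=\epsilon_j^{1/6}$ and using \eqref{gclose}, we obtain for large $j$
\[
 \E|\mu_0^G(I)-\mu_0^B(I)|\le C\epsilon_j^{1/24} .
\]
For large $r$, take the largest $r_j\le r$ and set $X_{r,I}=\mu_0^B(I)$. The error decays faster than any power of $r$. For the finitely many remaining $r$, set $X_{r,I}=0$.
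\end{proof}

\section{The Griffiths phase}\label{sec:G}
\subsection{The initial scale}
We first show that \eqref{window} is sufficient. The concavity argument is classical; see \cite{FG}.

\begin{lemma}\label{jensen}
If $\E\tanh(\beta J)<\tanh\beta_c$, then $\E\bra{\sigma_0\sigma_x}$ decays exponentially in $|x|$.
\end{lemma}
\begin{proof}
In a finite graph at zero field, the correlation depends on one coupling as $(a+a't_e)/(1+a''t_e)$. By Griffiths' inequalities this function is nondecreasing and $a''\ge0$, so it is concave. Apply Jensen's inequality to one edge after another. The mean correlation is then at most that of the homogeneous model with $t=\E\tanh(\beta J)$. That model is subcritical, so its correlations decay exponentially \cite{ABF}.
\end{proof}

\begin{lemma}\label{initial}
Assume Condition A and the decay bound in {\rm(H2)}. There is $\tau_0=\tau_0(d,M,D)>0$ such that Condition B holds on $[\tau,2\tau]$ for every $0<\tau\le\tau_0$.
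\end{lemma}
\begin{proof}
Let $B$ be a cube around the origin, and write $b(\sigma)=2^{-|B|}\prod(1+t_{uv}\sigma_u\sigma_v)$. Using two copies of the spins,
\[
 Z_B(\theta)^2\chi_B(0,y)=\frac12\sum_{\sigma,\sigma'}(\sigma_0-\sigma_0')(\sigma_y-\sigma_y')\,
 b(\sigma)b(\sigma')\,e^{i\theta\sum_x(\sigma_x+\sigma_x')} .
\]
Fix the function $\sigma+\sigma'$, and let $U$ be the set where it vanishes. An edge inside $U$ contributes $(1+t\sigma_u\sigma_v)^2$. Every other edge contributes a positive factor that does not depend on the spins in $U$. Expanding the product shows that the sum over these spins is nonnegative. So the left side is a trigonometric polynomial with nonnegative coefficients, and its modulus is largest at $\theta=0$.

If $\theta|B|\le1$, then $Z_B(\theta)\ge Z_B(0)\cos1\ge Z_B(0)/2$. Together with Griffiths' inequality this gives
\[
 |\chi_B(0,y)|\le4\bra{\sigma_0\sigma_y}.
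\]
Take $K'=[\tau/2,4\tau]$ and $r_0=\lceil\tau^{-1/(2d)}\rceil$. For small $\tau$ and $\theta\in K'$ we have $\theta|B_{r_0}(0)|\le1$, and therefore $\delta_{r_0}(\theta)\le Cr_0^{-119d}$. Also $\omega(\theta)\le2r_0^{2d}$, so the right side of \eqref{start} is at least $c_0r_0^{-118d}/4$. Hence Theorem~\ref{criterion} applies when $\tau$ is small.
\end{proof}

\subsection{A lower bound on the density of zeros}
We use two facts about the homogeneous model on cubes with free boundary conditions, with $\beta J\equiv b$.

If $b<\beta_c$, there is $\theta_1(b)>0$ such that no cube has a zero in $(0,\theta_1(b))$ \cite[Theorem~1]{JN}. For $b=0$ we may take $\theta_1=\pi/2$.

If $b>\beta_c$ and $\theta>0$, then a large cube $Q$ has at least $c(b,\theta)|Q|$ zeros in $(0,\theta)$, with $c(b,\theta)>0$. Otherwise the limiting distribution of the zeros, which is symmetric, would vanish near $0$. The free energy would then be analytic at $h=0$, in contradiction with the spontaneous magnetization.

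\begin{lemma}\label{lower}
Assume {\rm(H1)}, Condition A and $\beta J_-<\beta_c<\beta J_+$. Then Condition C holds on every compact interval $K\subset(0,\theta_1(\beta J_-))$.
\end{lemma}
\begin{proof}
By the two facts above and the continuity of zeros, we can fix a cube $Q$ and two compact intervals $T_-,T_+$ of positive length in $(\tanh\beta J_-,\tanh\beta J_+)$ with the following properties. If all couplings $t_e$ in $Q$ lie in $T_-$, then $Z_Q$ has no zero in $(0,\max K]$. If they all lie in $T_+$, then $Z_Q$ has more than $2|\partial Q|$ zeros in $(0,\min K)$. Let $T$ be the convex hull of $T_-\cup T_+$.

Place $Q$ in a large torus. On the edges of $Q$, sample independent uniform variables $t_e^-\in T_-$ and $t_e^+\in T_+$. Give the other edges their original law. By Lemma~\ref{edge}(ii), deleting the edges of $\partial Q$ changes the counting function by at most $|\partial Q|$. Hence, for every $\theta\in K$, the number $N_{\T_L}((0,\theta])$ is strictly larger with the couplings $t^+$ than with $t^-$.

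Move the couplings from $t^-$ to $t^+$, one edge at a time. Every point of an interval $I\subset K$ is crossed by a zero during this process. The ordered zeros are continuous, and the $e^{2i\lambda_j}$ are piecewise algebraic in the moving coupling, so the zeros are absolutely continuous in it. Thus
\begin{equation}\label{sweep}
 |I|\le\sum_{e\subset Q}\int_T\sum_j\one_I(\lambda_j)\Big|\frac{\partial\lambda_j}{\partial t_e}\Big|\,dt_e,
\end{equation}
where the other couplings have the values they hold while $e$ moves.

With $t_e$ uniform on $T$, each of these configurations has a law bounded by a constant times the original law, by (H1). The constant does not depend on $L$. In particular, by Lemma~\ref{minami} the zeros in $K$ are almost surely simple. At a simple zero, \eqref{weights} gives $\mu_x(\{\lambda_j\})=iZ[\sigma_x]/Z'(\lambda_j)$. For $e=uv$, Lemma~\ref{twospin} therefore yields
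\[
 \Big|\frac{\partial\lambda_j}{\partial t_e}\Big|
 \le\frac{\mu_u(\{\lambda_j\})+\mu_v(\{\lambda_j\})}{2\sqrt{t_e}} .
\]
Taking expectations in \eqref{sweep}, we get $|I|\le C\nu_L(I)$ with $C$ independent of $I$ and $L$. Now let $L\to\infty$.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem~\ref{main}]
The density of $t=\tanh(\beta J)$, multiplied by $t$, equals
\begin{equation}\label{density}
 p(J)\,\frac{\sinh(2\beta J)}{2\beta} .
\end{equation}
So (H1) implies Condition A. By (H2) and Griffiths' inequality, the homogeneous model with coupling $\beta J_-$ has finite susceptibility. The susceptibility is infinite for couplings at least $\beta_c$ \cite{Sim}, and hence $\beta J_-<\beta_c$. Put $\theta_0=\min\{\tau_0,\theta_1(\beta J_-)\}$. By Lemmas~\ref{initial} and~\ref{lower}, each $\theta\in(0,\theta_0)$ is an interior point of an interval on which Conditions B and C hold. Theorem~\ref{general} completes the proof.
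\end{proof}

\begin{proof}[Proof of Theorem~\ref{high}]
Choose $0<\beta_1\le c_1/4$ with $\E\tanh(\beta_1J)<\tanh\beta_c$, and let $\beta\le\beta_1$. The expression \eqref{density} is at most $C_1Je^{-c_1J/2}$. So (H1) holds, and Condition A holds with $M$ independent of $\beta$. By Lemma~\ref{jensen} and monotonicity in $\beta$, (H2) holds with $D$ independent of $\beta$. Lemma~\ref{initial} thus gives Condition B near each point of $(0,\tau_0]$, with $\tau_0$ independent of $\beta$.

For the remaining angles take $K'=[\tau_0/2,(\theta_*+\pi/2)/2]$ and $r_0=1$. When all couplings vanish, $S(B_1(0),0)=0$ and $Z_{B_1(0)}$ is bounded away from zero on $K'$. By continuity and bounded convergence, $\sup_{K'}\delta_1\to0$ as $\beta\to0$. Hence \eqref{start} holds for small $\beta$, and Theorem~\ref{criterion} gives Condition B near each point of $[\tau_0,\theta_*]$.

Since $J_-=0$, Lemma~\ref{lower} gives Condition C on every compact interval in $(0,\pi/2)$. We conclude by Theorem~\ref{general}.
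\end{proof}

\appendix
\section{The Lee--Yang theorem and the weights of the zeros}\label{app}
Call an edge weight $\psi:\{\pm1\}^2\to\C$ \emph{admissible} if
\[
 \psi(-,-)+\psi(+,-)z+\psi(-,+)z'+\psi(+,+)zz'\ne0\qquad\text{for }|z|,|z'|<1 .
\]
Asano's contraction lemma gives the following form of the Lee--Yang theorem.

\begin{theorem}[\cite{Asa,Rue}]\label{asano}
If every edge of a finite graph has an admissible weight, then
\[
 \sum_\sigma\prod_{uv}\psi_{uv}(\sigma_u,\sigma_v)\prod_{x:\,\sigma_x=1}z_x\ne0
 \qquad\text{whenever all }|z_x|<1 .
\]
\end{theorem}

We use it for the weights $\psi=(1+t\sigma_u\sigma_v+iw\sigma_v)e^{-\eta\sigma_v/2}$ with $t\ge0$ and $\eta\ge0$. With $\xi=e^{-\eta}z'$, the polynomial of this weight is
\begin{equation}\label{admissible}
 e^{\eta/2}(1+z)(1-\xi)\Big[\frac{1+\xi}{1-\xi}+t\,\frac{1-z}{1+z}-iw\Big].
\end{equation}
The real part of the bracket exceeds $\tanh(\eta/2)+\im w$. So $\psi$ is admissible when $\im w\ge-\tanh(\eta/2)$. The case $w=\eta=0$ is the Ising weight, for every $t\in[0,\infty)$.

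Put $z_x=e^{2i\theta_x}$, with all angles in the upper half-plane. For admissible weights, Theorem~\ref{asano} says that $Z\ne0$. The polynomial in the theorem is affine in $z_x$ and has no zero in the unit disc. Hence
\begin{equation}\label{schur}
 R_x:=\frac{Z[\one_{\sigma_x=1}]}{Z[\one_{\sigma_x=-1}]}
 \quad\text{satisfies}\quad|R_x|\le|z_x|,
 \qquad g_x=i\,\frac{1-R_x}{1+R_x}.
\end{equation}
In particular, $\im g_x>0$.

Finally, take Ising weights and angles $\theta_x=\theta+\alpha_x$ with real $\alpha_x$. Then $Z$ is real on the real axis, so all its zeros are real. Since $e^{i|V|\theta}Z$ is a polynomial of degree $|V|$ in $z=e^{2i\theta}$ with nonzero constant term, $Z$ is a constant multiple of $\prod_j\sin(\lambda_j-\theta)$. The function $g_x$ is analytic in $|z|<1$, has positive imaginary part, and equals $i$ at $z=0$. The Herglotz theorem therefore gives the probability measure $\mu_x$ in \eqref{weights}. The second identity in \eqref{weights} follows from
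\[
 \sum_xg_x=-Z'/Z=\sum_j\cot(\lambda_j-\theta)
\]
and the uniqueness of the representing measure.

\begin{thebibliography}{99}\small
\bibitem{ABF} M.~Aizenman, D.~Barsky and R.~Fern\'andez, The phase transition in a general class of Ising-type models is sharp, J. Stat. Phys. 47 (1987).
\bibitem{AM} M.~Aizenman and S.~Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, Comm. Math. Phys. 157 (1993).
\bibitem{Asa} T.~Asano, Theorems on the partition functions of the Heisenberg ferromagnets, J. Phys. Soc. Japan 29 (1970).
\bibitem{BBCKK} M.~Biskup, C.~Borgs, J.~Chayes, L.~Kleinwaks and R.~Koteck\'y, Partition function zeros at first-order phase transitions: a general analysis, Comm. Math. Phys. 251 (2004).
\bibitem{BCS} N.~Borgnia, J.-H.~Chung and J.~Shapiro, Comparing the Lee--Yang gap with the mass gap in the sub-critical planar Ising model, arXiv:2609.25348.
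\bibitem{BH} A.~J.~Bray and D.~Huifang, Griffiths singularities in random magnets: results for a soluble model, Phys. Rev. B 40 (1989).
\bibitem{CGK} J.-M.~Combes, F.~Germinet and A.~Klein, Generalized eigenvalue-counting estimates for the Anderson model, J. Stat. Phys. 135 (2009).
\bibitem{DMY} D.~Damanik, P.~Munger and W.~Yessen, Orthogonal polynomials on the unit circle with Fibonacci Verblunsky coefficients, II. Applications, J. Stat. Phys. 153 (2013).
\bibitem{DK} H.~von Dreifus and A.~Klein, A new proof of localization in the Anderson tight binding model, Comm. Math. Phys. 124 (1989).
\bibitem{DKP} H.~von Dreifus, A.~Klein and J.~F.~Perez, Taming Griffiths' singularities: infinite differentiability of quenched correlation functions, Comm. Math. Phys. 170 (1995).
\bibitem{FG} H.~Falk and G.~A.~Gehring, Correlation function and transition temperature bounds for bond-disordered Ising systems, J. Phys. C 8 (1975).
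\bibitem{Fin} H.~Finner, A generalization of H\"older's inequality and some probability inequalities, Ann. Probab. 20 (1992).
\bibitem{FS} J.~Fr\"ohlich and T.~Spencer, Absence of diffusion in the Anderson tight binding model for large disorder or low energy, Comm. Math. Phys. 88 (1983).
\bibitem{GK} F.~Germinet and F.~Klopp, Spectral statistics for random Schr\"odinger operators in the localized regime, J. Eur. Math. Soc. 16 (2014).
\bibitem{Gri} R.~B.~Griffiths, Nonanalytic behavior above the critical point in a random Ising ferromagnet, Phys. Rev. Lett. 23 (1969).
\bibitem{HM} P.~Hislop and P.~M\"uller, A lower bound for the density of states of the lattice Anderson model, Proc. Amer. Math. Soc. 136 (2008).
\bibitem{JN} J.~Jiang and C.~M.~Newman, Thermodynamic limit of the first Lee--Yang zero, Comm. Pure Appl. Math. 77 (2024); arXiv:2210.03602.
\bibitem{LY} T.~D.~Lee and C.~N.~Yang, Statistical theory of equations of state and phase transitions II, Phys. Rev. 87 (1952).
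\bibitem{Lie} E.~H.~Lieb, A refinement of Simon's correlation inequality, Comm. Math. Phys. 77 (1980).
\bibitem{Min} N.~Minami, Local fluctuation of the spectrum of a multidimensional Anderson tight binding model, Comm. Math. Phys. 177 (1996).
\bibitem{Mol} S.~Molchanov, The local structure of the spectrum of the one-dimensional Schr\"odinger operator, Comm. Math. Phys. 78 (1981).
\bibitem{Rue} D.~Ruelle, Extension of the Lee--Yang circle theorem, Phys. Rev. Lett. 26 (1971).
\bibitem{RL} J.~J.~Ruiz-Lorenzo, Griffiths singularities in the two-dimensional diluted Ising model, J. Phys. A 30 (1997).
\bibitem{Sim} B.~Simon, Correlation inequalities and the decay of correlations in ferromagnets, Comm. Math. Phys. 77 (1980).
\bibitem{Sto} M.~Stoiciu, The statistical distribution of the zeros of random paraorthogonal polynomials on the unit circle, J. Approx. Theory 139 (2006).
\bibitem{Weg} F.~Wegner, Bounds on the density of states in disordered systems, Z. Phys. B 44 (1981).
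\end{thebibliography}

\end{document}
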